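\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ba}{\bar a}
\newcommand{\bc}{\bar c}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sA}{\mathsf A}
\newcommand{\se}{\mathsf e}
\newcommand{\cS}{\mathcal S}
\newcommand{\on}{{\rm on}}
\newcommand{\off}{{\rm off}}
\newcommand{\fin}{f_{\rm in}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}\ }
\allowdisplaybreaks
\title[Uniqueness and the entropy bound]{Uniqueness for the Landau equation and the role of the entropy bound}
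\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the spatially inhomogeneous Landau equation with soft potentials. For $-2<\gamma<0$ we prove that a solution is determined by its initial datum if its mass density is bounded above and below and its entropy density and one velocity moment are bounded. The datum may be discontinuous and unbounded. For $-3\le\gamma\le-2$ the same holds under a weighted $L^p_v$ bound with $p>3/(5+\gamma)$. We construct solutions in these classes. We then show that the entropy bound cannot be removed. For every $-2<\gamma<0$ there are two distinct, strictly positive solutions with the same datum which satisfy all the other bounds, and whose entropy densities grow at most like $\log(1/t)$ as $t\searrow0$. The uniqueness proof combines a convex functional of the two solutions with velocity averaging. The counterexample is a self-similar chain of thin beams that carries a signal out of the initial time.
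\end{abstract}
\maketitle

\section{Introduction}

This paper asks which bounds make a solution of the spatially inhomogeneous Landau equation unique. Henderson, Snelson and Tarfulea \cite{HST} proved local existence for bounded data, and uniqueness for H\"older continuous data. Henderson and Wang \cite{HW} weakened the velocity modulus to a logarithmic one. Recently Wang \cite{W} showed that uniform continuity of the solutions suffices.

The regularity theory works in a much larger class. For moderately soft potentials it needs only that the mass density be bounded above and below and that the energy and entropy densities be bounded \cite{CSS,GIMV,HS}. We show that these bounds, with one higher moment, also give uniqueness. We also show that uniqueness fails without the entropy bound, even when there is no vacuum.

\subsection{The equation and the solution class}
Let $(t,x,v)\in[0,T]\times\R^3\times\R^3$, $Y=\partial_t+v\cdot\nabla_x$ and $\gamma\in[-3,0)$. Put
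\[
a(z)=|z|^{\gamma}\big(|z|^2\,\mathrm{Id}-z\otimes z\big),\qquad \ba^h=a*_vh,\qquad \beta^h=-2(|z|^\gamma z)*_vh .
\]
Then $\beta^h=\nabla_v\cdot\ba^h$. The function $\bc^h=-\nabla_v\cdot\beta^h$ equals $2(\gamma+3)|z|^\gamma*_vh$ if $\gamma>-3$ and $8\pi h$ if $\gamma=-3$. The Landau equation is $Yf=Q(f,f)$, where
\begin{equation}\label{L}
Q(f,h)=\nabla_v\cdot(\ba^f\nabla_vh-\beta^fh)=\ba^f:D_v^2h+\bc^fh=D_v^2:(\ba^fh)-2\nabla_v\cdot(\beta^fh).
\end{equation}
We write $\jv=(1+|v|^2)^{1/2}$ and $\|h\|_{p,k}=\|\jv^kh\|_{L^p(\R^3_v)}$.

\begin{definition*}
A \emph{solution} on $[0,T]$ is a nonnegative function $f\in C([0,T];L^1_{\rm loc}(\R^6))$ such that $\|f(t,x)\|_{1,2}$ is bounded, $f$ is bounded on $[\tau,T]\times\R^6$ for each $\tau>0$, $\nabla_vf\in L^2_{\rm loc}((0,T]\times\R^6)$, and $Yf=Q(f,f)$ in the sense of distributions.
\end{definition*}

No rate is assumed for the growth of $f$ as $t\searrow0$. Throughout, we fix
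\begin{equation}\label{p}
p\in[1,\tfrac85]\quad\text{with}\quad p>\frac3{5+\gamma},\qquad k\ge1600 .
\end{equation}
The value $p=1$ is allowed exactly when $\gamma>-2$. We have not tried to lower $k$.

\subsection{Main results}

\begin{theorem}[Uniqueness]\label{thm:uniq}
Let $\gamma\in[-3,0)$ and $K>0$. Let $f$ and $g$ be solutions on $[0,T]$ with $f(0)=g(0)$. Suppose that both satisfy, for a.e.\ $(t,x)$,
\begin{itemize}
\item[\rm(A1)] $\int f\dd v\ge K^{-1}$ and $\|f\|_{p,k}\le K$,
\item[\rm(A2)] $\int f^p\log(e+f)\dd v\le K$.
\end{itemize}
Then $f=g$.
\end{theorem}

For $p=1$, the hypotheses bound the mass, one moment and the entropy. For $p>1$, hypothesis (A2) can be dropped by lowering $p$ slightly. In the Coulomb case any exponent above the scaling value $3/2$ is allowed.

\begin{theorem}[Existence]\label{thm:exist}
Let $\gamma\in[-3,0)$. Suppose that $0\le\fin(x,v)\le\mathsf m(v)$, where
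\[
\int\jv^{p(k+100)}\,\mathsf m^p\log(e+\mathsf m)\dd v<\infty .
\]
Suppose also that, for some $\delta>0$,
\begin{equation}\label{nd}
\text{for every $x_0$ there is $v_0\in B_{1/\delta}$ such that $\fin\ge\delta$ on $B_\delta(x_0)\times B_\delta(v_0)$.}
\end{equation}
Then for some $T,K>0$ there is a solution on $[0,T]$ with datum $\fin$ that satisfies {\rm(A1)} and {\rm(A2)}.
\end{theorem}

\begin{theorem}[Non-uniqueness without the entropy bound]\label{thm:non}
Let $\gamma\in(-2,0)$ and $p=1$. There are $T,K>0$ and two solutions $f,g$ on $[0,T]$ with $f(0)=g(0)$, such that $f(t_n)\ne g(t_n)$ along a sequence $t_n\searrow0$. Both satisfy {\rm(A1)} and
\[
f\ge K^{-1}\jv^{-k-200},\qquad \int f\log(e+f)\dd v\le K\log(e/t).
\]
\end{theorem}

\begin{remark}[Comparison with \cite{W}]
Theorem~\ref{thm:uniq} removes both the continuity and the boundedness of the data required in \cite{W}. On the other hand, \cite{W} needs fewer moments, allows distributional solutions, and assumes a lower bound for only one of the two solutions.
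\end{remark}

\begin{remark}
The counterexample uses $a(0)=0$, so it does not cover $\gamma\le-2$. We do not decide whether the condition on $p$ is sharp in that range.
\end{remark}

\subsection{Strategy of the proof}
Let $w=f-g$. The equation for $w$ contains $\ba^w:D_v^2g$, and $D_v^2g$ is of size $1/t$. The papers \cite{HST,HW,W} obtain a small factor from the continuity of the solutions. We obtain it from $\ba^w$, which is a velocity average. We estimate
\[
E(t)\approx\iint\frac{w^2}{\Xi(f+g)}\dd x\dd v,\qquad \Xi(s)\approx s^{2-p}(\log s)^{-7/8}.
\]
The integrand is convex in $(f,g)$, and this gives $E'\lesssim t^{-1}\|\ba^w\|_{L^2_x}^2$ up to harmless terms. Where $f+g$ is below a small negative power of $t$, velocity averaging shows that $\ba^w$ is smaller than $E^{1/2}$ by a power of $t$. Elsewhere, (A2) gives a logarithmic gain. The resulting rate $t^{-1}|\log t|^{-35/32}$ is integrable.

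For Theorem~\ref{thm:non} we add to a smooth background a sequence of thin beams, moving alternately to the right and to the left. Beam $n$ has bounded mass density and occupies a layer of width $l_n^{1/2}$ in $v_3$, where $l_n=L^{-n}$. Since $a(0)=0$, a beam hardly diffuses itself. It passes beam $n+1$ at a time of order $l_n$, but at a different height $x_3$. If beam $n+1$ has not been heated, the two miss each other. If it has been heated, it spreads in $x_3$ and heats beam $n$. We show that both alternatives pass from each beam to the next. Heating one very small beam therefore changes the solution by a fixed amount, while it changes the datum arbitrarily little.

\subsection{Related work}
The conditional regularity program goes back to Silvestre \cite{Si}; see \cite{IS} for the Boltzmann equation. We use the change of variables of Cameron, Silvestre and Snelson \cite{CSS}, the estimates of Golse, Imbert, Mouhot and Vasseur \cite{GIMV}, and the Schauder estimate of \cite{HW}. The entropy bound is not needed for continuation \cite{HSTmass,GHS}, or for regularity under pressure and moment bounds \cite{FRW}. Theorem~\ref{thm:non} shows that uniqueness differs in this respect.

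Alonso, Gualdani and Sun \cite{AGS} prove uniqueness of continuous solutions when a viscosity is added. Deng and Sakamoto \cite{DS} study uniqueness of weak solutions of the non-cutoff Boltzmann equation. For the homogeneous Landau equation, unbounded data are treated in \cite{FG,GGL,HJL}. Our convex functional is related to the relative entropy method of Tabary \cite{Tabary}. The averaging argument is a variant of \cite{GLPS,DL}.

The idea of producing non-uniqueness by a cascade from small to large scales appears in the work of Coiculescu and Palasek \cite{CP} on the Navier--Stokes equations. Non-uniqueness of renormalized solutions of the hard-sphere Boltzmann equation was recently obtained in \cite{OA}.

\section{The coefficients}\label{sec:coef}
Let $S_v$ be the positive symmetric matrix defined by
\[
|S_v\xi|^2=\jv^\gamma\big(|\xi|^2+|v\wedge\xi|^2\big).
\]
Then $\jv^{-3/2}\le S_v\le\jv$ and $\det S_v\ge\jv^{-5/2}$. Also $|S_v\xi|$ and $|S_{v'}\xi|$ are comparable when $|v-v'|\le1$. We put $\nu=\frac12\min\{1,5+\gamma-3/p\}>0$.

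\begin{lemma}\label{lem:coef}
Let $h=h(v)$ and $0<\varrho\le1$.
\begin{itemize}
\item[\rm(a)] $\xi\cdot\ba^{|h|}(v)\xi\le C\|h\|_{p,4}|S_v\xi|^2$.
\item[\rm(b)] If $\|h\|_{p,4}\le1$ and $|h|\le\varrho^{-3/p}$, then $|\bc^h|\le C\varrho^{-2+\nu}$ and $|\beta^h|\le C\jv\varrho^{-1+\nu}$. The contribution of $|z|\ge\varrho$ to $\beta^h$ obeys this bound without the pointwise assumption.
\item[\rm(c)] Let $h\ge0$. Suppose that for every line, $h$ has mass at least $\delta$ on the set of points of $B_{1/\delta}$ at distance at least $\delta$ from that line. Then $\xi\cdot\ba^h(v)\xi\ge c(\delta)|S_v\xi|^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $z=v-u$, so that $\xi\cdot a(z)\xi=|z|^\gamma|z\wedge\xi|^2$.

(a) If $|z|\ge\jv/4$, this is at most $C\jb u^2|S_v\xi|^2$, and $\|h\|_{1,2}\le C\|h\|_{p,4}$. If $|z|\le\jv/4$, then $\jb u$ is comparable to $\jv$. By \eqref{p}, the $L^{p'}$ norm of $|z|^{\gamma+2}$ on this ball is at most $C\jv^{\gamma+4}$, and we apply H\"older's inequality.

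(b) For $s>-3$, use the pointwise bound on $|z|\le\varrho$ and H\"older's inequality on $\varrho\le|z|\le1$. This gives
\[
\int_{|z|\le1}|z|^s|h(v-z)|\dd z\le C(1+\varrho^{s+3-3/p})\log(e/\varrho).
\]
Take $s=\gamma$ and $s=\gamma+1$. The region $|z|\ge1$ is controlled by $\|h\|_{1,2}$. The bound for $\bc^h$ is immediate when $\gamma=-3$.

(c) Let $|\xi|=1$. Then $|z\wedge\xi|$ is the distance from $u$ to the line $v+\R\xi$. On the given set it is at least $\max\{\delta,|v\wedge\xi|-1/\delta\}$, and $|z|^\gamma\ge c\jv^\gamma$ there.
\end{proof}

The hypothesis of (c) follows from (A1) and (A2), because these make $f(t,x,\cdot)$ tight and uniformly integrable. It also follows from a positive lower bound on a ball.

\section{Local estimates}\label{sec:local}
In this section $T\le1$ and $f$ is a solution with
\begin{equation}\label{H}
\|f(t,x)\|_{p,k}\le K,\qquad \xi\cdot\ba^f(t,x,v)\xi\ge\lambda|S_v\xi|^2 .
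\end{equation}
We do not assume (A2). Constants depend on $\gamma,p,k,K,\lambda$. A \emph{subsolution} is a weak subsolution of $Yh=Q(f,h)$.

\subsection{Linear theory and boxes}
Let $Q_r=(-r^2,0]\times B_{r^3}\times B_r$. We use the following known estimates.

\begin{theorem}\label{thm:lin}
Consider $Yh=\nabla_v\cdot(A\nabla_vh)+B\cdot\nabla_vh+ch$ in $Q_2$, where $\Lambda^{-1}\le A\le\Lambda$ and $|B|+|c|\le\Lambda$. There are $C$ and $\alpha\in(0,1)$, depending only on $\Lambda$, such that:
\begin{itemize}
\item[\rm(a)] nonnegative weak subsolutions satisfy $\sup_{Q_{3/2}}h\le C\|h\|_{L^1(Q_2)}$;
\item[\rm(b)] weak solutions satisfy $\|h\|_{C^\alpha(Q_1)}\le C\sup_{Q_{3/2}}|h|$.
\end{itemize}
If moreover $B=-\nabla_v\cdot A$, and $A,c$ have norm at most $\Lambda'$ in $L^\infty_tC^\alpha_{x,v}(Q_1)$, then
\begin{itemize}
\item[\rm(c)] weak solutions satisfy $\sup_{Q_{1/2}}|D_v^2h|\le C(\Lambda,\Lambda')\sup_{Q_1}|h|$.
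\end{itemize}
\end{theorem}

Parts (a) and (b) are from \cite{GIMV}; see \cite{GM} for the $L^1$ form of (a). Part (c) follows from \cite[Theorem 1.1]{HW} by interpolation. The qualitative regularity assumed there is supplied by the solvability theory of \cite{DY}.

Given $z_0=(t_0,x_0,v_0)$ and $0<\varrho\le\sqrt{t_0}$, put $S=S_{v_0}$ and $r=\frac14\varrho\jb{v_0}^{-3}$. The \emph{box of size $\varrho$ at $z_0$} is the image of $Q_2$ under
\[
(s,y,u)\longmapsto\big(t_0+r^2s,\ x_0+r^2sv_0+r^3Sy,\ v_0+rSu\big).
\]
On the box we have $t_0-t\le\varrho^2/4$, $|v-v_0|\le\varrho$ and $|x-x_0-(t-t_0)v_0|\le\varrho^3$. Each time slice has volume at least $c\varrho^{12}\jb{v_0}^{-41}$. In the variables $(s,y,u)$, the equation $Yh=Q(f,h)$ has coefficients
\[
A=S^{-1}\ba^fS^{-1},\qquad B=-rS^{-1}\beta^f,\qquad c=r^2\bc^f .
\]
The matrix $A$ is uniformly elliptic by \eqref{H} and Lemma~\ref{lem:coef}(a). Thus Theorem~\ref{thm:lin} applies whenever $\bc^f\le C\varrho^{-2}$ and $|\beta^f|\le C\jv\varrho^{-1}$ on the box.

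\begin{lemma}\label{lem:sup}
We have $f\le Ct^{-3/(2p)}$. Consequently $\bc^f\le Ct^{-1+\nu/2}$ and $|\beta^f|\le C\jv t^{-1/2}$.
\end{lemma}
\begin{proof}
Fix $\tau>0$ and let $N=1+\sup_{t>\tau}(t-\tau)^{3/(2p)}\|f(t)\|_\infty$, which is finite. Given $z_0$ with $t_0>\tau$, take
\[
\varrho=(t_0-\tau)^{1/2}N^{-p(1-\nu/2)/3}.
\]
Lemma~\ref{lem:coef}(b), at the scale $(t_0-\tau)^{1/2}N^{-p/3}$, gives the required bounds for $\bc^f$ and $\beta^f$ on the box. So $f(z_0)$ is at most $C$ times the average of $f$ over the box. By \eqref{H}, this average is at most $C\varrho^{-3/p}$. Hence $N\le CN^{1-\nu/2}$, that is, $N\le C$. Let $\tau\to0$ and use Lemma~\ref{lem:coef}(b) again.
\end{proof}

\subsection{Pointwise bounds by local averages}
Let
\[
G_t(x,v)=t^{-6}\Big(1+\frac{|v|^2}t+\frac{|x|^2}{t^3}\Big)^{-4},\qquad \tilde f(t)=G_t*_{x,v}\big(\jv^{200}f(t)\big).
\]
The integral of $G_t$ over $\R^6$ does not depend on $t$. Therefore
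\begin{equation}\label{tilde}
\|\tilde f\|_{L^p_v}\le C,\qquad \tilde f\le Ct^{-3/(2p)},\qquad |\nabla_v^i\nabla_x^{j}\tilde f|\le C_{ij}\,t^{-i/2-3j/2}\tilde f .
\end{equation}

\begin{proposition}\label{prop:local}
\begin{itemize}
\item[\rm(a)] Let $h\ge0$ be a subsolution, continuous up to $t=0$, with $\|h(t,x)\|_{1,j}$ bounded. Then
\[
h(t,x,v)\le C_j\jv^{100-j}\big[G_t*\big(\jv^jh(0)\big)\big](x-tv,v).
\]
\item[\rm(b)] If $\frac12\le t/\tau\le2$, then $\tilde f(t,x+(t-\tau)v,v)\le C\jv^8\tilde f(\tau,x,v)$.
\item[\rm(c)] $f+t|D_v^2f|\le C\jv^{-100}\tilde f$ and $t|\nabla_vf|^2\le C\jv^{-100}f\tilde f$.
\end{itemize}
\end{proposition}
\begin{proof}
\step{Step 1: transport of the local mass.}
Fix $z_0$. For $0\le s\le\min\{2t_0,T\}$ let
\[
\omega=\jv^jD^{-4},\qquad D=1+\frac{|v-v_0|^2}{t_0\jb{v_0}^2}+\frac{|x-x_0-(s-t_0)v_0|^2}{t_0^3\jb{v_0}^2}.
\]
We have $|YD|\le D/t_0$ and $\jv\le2\jb{v_0}D^{1/2}$. Hence $|\nabla_v^i\omega|\le C(\sqrt{t_0}\jv)^{-i}\omega$ for $i=1,2$. By Lemmas~\ref{lem:coef}(a) and~\ref{lem:sup},
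\[
|Y\omega+\ba^f:D_v^2\omega+2\beta^f\cdot\nabla_v\omega|\le C(st_0)^{-1/2}\omega .
\]
We test with $\omega$ and apply Gronwall's inequality. For a subsolution this gives $\iint\omega h(s')\le C\iint\omega h(s)$ when $s\le s'$. For $h=f$ it gives the same bound for any order of $s$ and $s'$. Moreover
\[
1\le \frac{t_0^{-6}D^{-4}}{G_{t_0}(x-x_0-(s-t_0)v_0,\,v-v_0)}\le\jb{v_0}^8 .
\]
Taking $j=200$ proves (b).

\step{Step 2: pointwise bounds.}
On the box of size $\sqrt{t_0}$ we have $\omega\ge c\jb{v_0}^j$. By Theorem~\ref{thm:lin}(a), on the image of $Q_{3/2}$,
\[
h\le C\jb{v_0}^{41-j}\,t_0^{-6}\sup_{s\le t_0}\iint\omega h(s).
\]
With Step 1 this proves (a). It also shows that $f\le C\jb{v_0}^{-151}\tilde f(z_0)$ on the same set.

\step{Step 3: derivatives.}
Let $|v-v'|\le1$ and $\mathsf d=t^{-3/2}|x-x'|+t^{-1/2}|v-v'|$. In the box at $(t,x,v)$, the rescaled distance between the two points is at most $C\jv^{11}\mathsf d$. Use Theorem~\ref{thm:lin}(b) if this distance is less than $1$, and Step 2 at both points otherwise. We get
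\[
|f(t,x,v)-f(t,x',v')|\le C\mathsf d^\alpha\jv^{-100}\big(\tilde f(t,x,v)+\tilde f(t,x',v')\big).
\]
By \eqref{tilde}, Lemma~\ref{lem:coef}(a),(b) applies to the function
\[
u\longmapsto\mathsf d^{-\alpha}\big(f(t,x,u)-f(t,x',u+v'-v)\big).
\]
It shows that the rescaled coefficients $A$ and $c$ are bounded in $L^\infty_tC^\alpha_{x,v}$ in each box of size $\sqrt{t_0}$. Theorem~\ref{thm:lin}(c) now gives the bound for $D_v^2f$. Finally, $f\ge0$, and $\tilde f$ varies by a bounded factor on velocity balls of radius $\sqrt t$. Taylor's formula on such a ball gives the bound for $\nabla_vf$.
\end{proof}

\section{Proof of Theorem~\ref{thm:uniq}}\label{sec:uniq}
Both solutions satisfy \eqref{H}, and we may assume $T\le\frac12$. Put $w=f-g$, $F=f+g$, $\tilde F=\tilde f+\tilde g$ and $q=p/(2-p)$. Define
\[
\ell(s)=\log(e^{10}+s),\qquad \Xi(s)=(e^{10}+s)^{2-p}\ell(s)^{-7/8},\qquad \Phi(f,g)=\frac{w^2}{\Xi(F)} .
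\]
The function $\Xi$ is increasing and concave, with $s\Xi'\le\Xi$ and $s^2|\Xi''|\le C\Xi$. Let
\[
\omega=\jv^{20}\big\langle x/\jv\big\rangle^{-4},\qquad E(t)=\iint\omega\Phi\dd x\dd v,\qquad \se(t,x)=\int\jv^{20}\Phi\dd v .
\]
Then $\jb x^{-4}\jv^{20}\le\omega\le\jb x^{-4}\jv^{24}$, $|Y\omega|\le C\omega$, and $|\nabla_v^i\omega|\le C\jv^{-i}\omega$. For a function $h$ of $v$ we write
\[
[h]=\sup_v\jv^{-2}|\ba^h(v)|\le C\|h\|_{p,4}.
\]

\subsection{Preliminary bounds}
H\"older's inequality between (A1) and (A2), followed by Jensen's inequality, gives
\begin{equation}\label{ent}
\int\tilde F^p\ell(\tilde F)^{7/8}\dd v\le C,\qquad \int\jv^{24}F^p\ell(F)^{15/16}\dd v\le C .
\end{equation}
We have $\Phi\le CF^p\ell(F)^{7/8}$ and $\Phi\le CF|w|$. Hence $E$ is bounded. Since $w(t)\to0$ in $L^1_{\rm loc}$, the second bound in \eqref{ent} and (A1) show that $E(t)\to0$ as $t\searrow0$.

The function $\jv^{-4}\Xi(F)$ is bounded in $L^1_v\cap L^q_v$. Thus, for any set $B\subset\R^3$,
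\begin{equation}\label{CS}
\|\mathbf 1_Bw\|_{p,4}^2\le\se\,\big\|\mathbf 1_B\jv^{-12}\Xi(F)\big\|_{L^q_v}\le C\se .
\end{equation}

\begin{lemma}\label{lem:fisher}
For every $(t,x)$ with $t>0$,
\[
\int\jv^{50}\,\frac{g^2+t|\nabla_vg|^2}{\Xi(F)}\dd v\le C,\qquad \int\jv^{40}\,\frac{|\beta^w|^2g^2}{\Xi(F)}\dd v\le Ct^{-1+\nu}\se .
\]
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:local}(c), the first integrand is at most $C\jv^{-50}(1+\tilde g^p\ell(\tilde g)^{7/8})$. So the first bound follows from \eqref{ent}.

For the second, split the kernel of $\beta^w$ at $|z|=\sqrt t$. By Lemma~\ref{lem:coef}(b) and \eqref{CS}, the square of the outer part is at most $C\jv^2t^{-1+\nu}\se$, and we use the first bound. By Young's inequality, the squared $L^2_v$ norm of the inner part is at most
\[
Ct^{\gamma+4}\|w\|_{L^2_v}^2\le Ct^{\gamma+4}\,t^{-3(2-p)/(2p)}\,\se .
\]
Also $\jv^{40}g^2/\Xi(F)\le Ct^{-3/2}\log(e/t)$. The product has the power $t^{4+\gamma-3/p}\le t^{-1+2\nu}$.
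\end{proof}

\subsection{The energy inequality}
\begin{lemma}\label{lem:energy}
For $t>0$,
\[
E'(t)\le Ct^{-1+\nu/2}E(t)+\frac Ct\int\jb x^{-4}[w]^2\dd x .
\]
\end{lemma}
\begin{proof}
The Hessian of $\Phi$ in the direction $(\dot f,\dot g)$ is
\[
\mathcal H=\frac2\Xi\Big(\dot w-\frac{w\Xi'}\Xi\dot F\Big)^2-\frac{w^2\Xi''}{\Xi^2}\dot F^2\ge0 .
\]
Since $|w|\le F$, we have $\Phi_{gg}\le C/\Xi$, $\Phi_g^2\le C\Phi/\Xi$ and $f\Phi_f+g\Phi_g\le2\Phi$.

Write $Yg=Q(f,g)-\nabla_v\cdot J$ with $J=\ba^w\nabla_vg-\beta^wg$. Let $\mathcal D=\sum_i\mathcal H[\partial_{v_i}f,\partial_{v_i}g]$. By the chain rule and \eqref{H},
\[
Y\Phi\le\ba^f:D_v^2\Phi-\lambda\jv^{-3}\mathcal D+2\bc^f\Phi-\Phi_g\nabla_v\cdot J .
\]
We integrate against $\omega$. The integrations by parts are justified by Proposition~\ref{prop:local}(c). In the first term we move both derivatives onto $\omega\ba^f$. By Lemma~\ref{lem:sup}, the first and third terms and the term with $Y\omega$ contribute at most $Ct^{-1+\nu/2}E$.

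The last term gives $\iint(\omega J\cdot\nabla_v\Phi_g+\Phi_gJ\cdot\nabla_v\omega)$. The Cauchy--Schwarz inequality for $\mathcal H$ gives $|\nabla_v\Phi_g|^2\le\Phi_{gg}\mathcal D$. After absorbing $\mathcal D$, we are left with
\[
CE+C\iint\omega\jv^3\frac{|J|^2}{\Xi(F)}\dd x\dd v .
\]
Lemma~\ref{lem:fisher} concludes the proof.
\end{proof}

\subsection{Velocity averaging}
\begin{lemma}\label{lem:avg}
Let $I=(\tau/2,\tau)$ and $\Lambda\ge1$. Let $Z_{\rm hi}$ be the part of $Z$ with $x$-frequencies $|\xi|\ge2\Lambda^6/\tau$. Then
\[
\|Z_{\rm hi}\|^2_{L^2(I\times\R^3_x;H^{-4}_v)}\le\frac C\Lambda\Big(\|Z\|_{L^2(I\times\R^6)}^2+\tau^2\|YZ\|^2_{L^2(I\times\R^3_x;H^{-2}_v)}\Big).
\]
\end{lemma}
\begin{proof}
Take the Fourier transform in $(x,v)$. Put $\eta(t)=\eta_0-t\xi$ and $y(t)=\hat Z(t,\xi,\eta(t))$, so that $y'=\widehat{YZ}$ along this line. We estimate $\int_I\jb\eta^{-8}|y|^2\dd t$.

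The times at which $|\eta|\ge\Lambda$ contribute at most $\Lambda^{-8}\int_I|y|^2$. The other times form an interval of length at most $2\Lambda/|\xi|$. Each of them lies in an interval $J\subset I$ of length $|J|=\Lambda^2/|\xi|$. On $J$ we have $|\eta|\le2\Lambda^2$, and
\[
|y(t)|^2\le\frac2{|J|}\int_J|y|^2+2|J|\int_J|y'|^2 .
\]
These times therefore contribute at most $C\Lambda^{-1}\int_I|y|^2+C\Lambda^{11}|\xi|^{-2}\int_I\jb\eta^{-4}|y'|^2$. Integrate in $(\xi,\eta_0)$.
\end{proof}

\begin{proposition}\label{prop:gain}
Let $E^*(\tau)=\sup_{t\le\tau}E(t)$. For $0<\tau\le T$,
\[
\frac1\tau\int_{\tau/2}^\tau\!\int\jb x^{-4}[w]^2\dd x\dd t\le C|\log\tau|^{-35/32}E^*(\tau).
\]
\end{proposition}
\begin{proof}
Put $R=\tau^{-1/500}$ and $W=\jb x^{-2}\jv^4w$. For a function $Z$ of $v$ let $\lceil Z\rceil=[\jv^{-4}Z]$. We must estimate $\lceil W\rceil$ in $L^2_{t,x}$.

\step{Step 1: two bounds for the seminorm.}
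The kernels $u\mapsto\jv^{-2}\jb u^{-4}a(v-u)$ are bounded in $L^2\cap L^{p'}$, uniformly in $v$. By \eqref{p}, translation by a vector of length $\varrho\le1$ changes them by at most $C\varrho^\nu$ in $L^{p'}$. Mollifying them at the scale $1/R$, we obtain
\begin{equation}\label{semi}
\lceil Z\rceil\le C\|Z\|_{L^p},\qquad \lceil Z\rceil\le CR^4\|Z\|_{H^{-4}}+CR^{-\nu}\|Z\|_{L^p}.
\end{equation}
By \eqref{CS}, $\|W\|^2_{L^2_xL^p_v}\le CE$.

\step{Step 2: the equation for $W$.}
We have $Yw=D_v^2:(\ba^fw+\ba^wg)-2\nabla_v\cdot(\beta^fw+\beta^wg)$. Multiplying by the weight gives $YW=D_v^2:U_2+\nabla_v\cdot U_1+U_0$. By Lemmas~\ref{lem:sup} and~\ref{lem:fisher} and \eqref{CS},
\begin{equation}\label{U}
\iint\jv^4\,\frac{W^2+|U_2|^2+t|U_1|^2+t|U_0|^2}{\Xi(F)}\dd x\dd v\le CE(t).
\end{equation}
Since $\int\jv^{-4}\Xi(F)\dd v\le C$, it follows that $\|U_i\|_{L^2_xL^1_v}\le Ct^{-1/2}E^{1/2}$.

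\step{Step 3: low frequencies.}
Let $\Lambda=R^{10}$ and $\xi_0=2\Lambda^6/\tau$. Let $\Pi$ be a smooth Fourier cutoff in $x$, equal to $1$ for $|\xi|\le\xi_0$ and to $0$ for $|\xi|\ge2\xi_0$. It is bounded on $L^2_xL^p_v$, uniformly in $\xi_0$.

On the range of $\Pi$, free transport over a time at most $\tau$ has norm at most $C(\tau\xi_0)^4\le CR^{240}$ on $L^2_xH^{-4}_v$. We have $L^1_v\subset H^{-2}_v$, and $W(t)\to0$ in $L^2_xL^p_v$ as $t\searrow0$. Duhamel's formula and Step 2 give, for $t\le\tau$,
\[
R^4\|\Pi W(t)\|_{L^2_xH^{-4}_v}\le CR^{244}\tau^{1/2}E^*(\tau)^{1/2}\le CR^{-1}E^*(\tau)^{1/2}.
\]

\step{Step 4: a transported cutoff.}
Let $\chi_0:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $t\in(\tau/2,\tau)$ put
\[
\chi(t,x,v)=\chi_0\big(R^{-1}\tilde F(\tau,x+(\tau-t)v,v)\big).
\]
Then $Y\chi=0$, and $|\nabla_v^i\chi|\le C\tau^{-i/2}$ by \eqref{tilde}. By Proposition~\ref{prop:local}(b),(c),
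\[
F\le CR\quad\text{on }\operatorname{supp}\chi,\qquad\qquad \tilde F\ge cR\jv^{-8}\quad\text{where }\chi\ne1 .
\]

\step{Step 5: the part where $F$ is moderate.}
We have $\Xi(F)\le CR$ on $\operatorname{supp}\chi$, and
\[
Y(\chi W)=D_v^2:(\chi U_2)+\nabla_v\cdot(\chi U_1-2U_2\nabla_v\chi)+\chi U_0-U_1\cdot\nabla_v\chi+U_2:D_v^2\chi .
\]
So \eqref{U} gives $\|\chi W\|_{L^2_{x,v}}^2+\tau^2\|Y(\chi W)\|^2_{L^2_xH^{-2}_v}\le CRE$. By Lemma~\ref{lem:avg},
\[
\frac{R^8}\tau\int_{\tau/2}^\tau\|(1-\Pi)(\chi W)\|^2_{L^2_xH^{-4}_v}\dd t\le CR^{-1}E^*(\tau).
\]

\step{Step 6: the remaining part.}
We apply \eqref{CS} with $B=\{v:\chi(t,x,v)\ne1\}$. The region $|v|\ge R^{1/16}$ contributes at most $CR^{-1/2}$ to the $L^q$ norm. On the rest of $B$ we have $\tilde F\ge cR^{1/2}$, and so
\[
\Xi(F)^q\le C|\log\tau|^{-7(q+1)/8}\,\tilde F^p\ell(\tilde F)^{7/8}.
\]
Since $\frac78\cdot\frac{q+1}q=\frac7{4p}\ge\frac{35}{32}$, \eqref{ent} yields
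\[
\|(1-\chi)W\|_{L^2_xL^p_v}^2\le C|\log\tau|^{-35/32}E .
\]

Finally, write $W=\Pi W+(1-\Pi)(\chi W)+(1-\Pi)((1-\chi)W)$. Use the second bound in \eqref{semi} for the first two terms and the first bound for the third.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
Integrate Lemma~\ref{lem:energy} from $t=0$, and apply Proposition~\ref{prop:gain} on dyadic intervals. For $\tau\le T$ we get
\[
E^*(\tau)\le C\Big(\tau^{\nu/2}+\sum_{i\ge0}|\log(2^{-i}\tau)|^{-35/32}\Big)E^*(\tau).
\]
The factor tends to zero with $\tau$. Hence $f=g$ on an interval whose length depends only on $\gamma,p,k,K$. Repeating the argument covers $[0,T]$.
\end{proof}

\section{Proof of Theorem~\ref{thm:exist}}\label{sec:exist}
Call a datum \emph{regular} if it is nonnegative and uniformly continuous, satisfies \eqref{nd}, and is bounded by a multiple of $\jv^{-k-200}$. By \cite[Theorem 1.2 and Proposition 3.1]{HST}, a regular datum has a uniformly continuous solution with the same decay, classical for $t>0$. Its lifespan is bounded below in terms of $\|\jv^{k+200}\fin\|_\infty$.

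Suppose that this solution satisfies $\|f\|_{p,k}\le K$. Then the function
\[
\delta\Big(1-C_{K,\delta}\,t-\frac{|x-x_0|^2+|v-v_0|^2}{\delta^2}\Big)_+
\]
is a subsolution, by Lemma~\ref{lem:coef}(a). So $f$ has a positive lower bound on a velocity ball at every $x$, up to a time $T(K,\delta)$. By Lemma~\ref{lem:coef}(c), \eqref{H} holds up to that time, and Section~\ref{sec:local} applies.

If $\bar f$ is a classical supersolution, then $(f-\bar f)_+$ is a subsolution. We estimate it by Proposition~\ref{prop:local}(a). In particular, it vanishes if it vanishes initially.

\begin{lemma}\label{lem:approx}
Let $\fin^n$ be regular data with a common $\delta$ and $\|\fin^n\|_{p,k}\le K/2$. Let $T_0\le T(K,\delta)$. Suppose that for every $T\le T_0$, the bound $\|f^n\|_{p,k}\le K$ on $[0,T]$ implies $\|f^n(T)\|_{p,k}\le K/2$. Then the solutions $f^n$ exist on $[0,T_0]$. If $\fin^n\to\fin$ in $L^1_{\rm loc}$, a subsequence converges locally uniformly for $t>0$ to a solution with datum $\fin$ that satisfies {\rm(A1)} for some constant.
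\end{lemma}
\begin{proof}
As long as $\|f^n\|_{p,k}\le K$, Lemma~\ref{lem:sup} shows that $\exp(Ct^{\nu/2})\jv^{-k-200}$ is a supersolution. So the weighted supremum norm stays bounded and $f^n$ can be continued. A continuity argument gives existence on $[0,T_0]$.

Theorem~\ref{thm:lin}(b) and Proposition~\ref{prop:local}(c) give local equicontinuity, gradient bounds and decay in $v$ for $t>0$. So a subsequence converges and the equation passes to the limit.

For $\phi\in C_c^\infty(\R^6)$, Kato's inequality gives
\[
Y|f^n-\phi|\le Q(f^n,|f^n-\phi|)+|Q(f^n,\phi)-Y\phi| .
\]
Testing with a fixed cutoff $\chi\geq0$, we get $\iint\chi|f^n(t)-\phi|\le\iint\chi|\fin^n-\phi|+C_{\phi,\chi}t^{\nu/2}$. Let $n\to\infty$, then $t\to0$, and then let $\phi$ approximate $\fin$. This proves continuity at $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $\fin^n$ be the mollification at scale $1/n$ of $\min\{\fin,n\}\mathbf 1_{\{|v|\le n\}}$. For large $n$ these data are regular, with $\delta/2$ in place of $\delta$. They are bounded by the mollification $\mathsf m^n$ of $\mathsf m$.

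Fix $K=4(\|\mathsf m\|_{p,k}+\|\jv^{-4}\|_{L^p}+1)$. Given $\eta\in(0,1)$, choose $0\le\mathsf m_1\in C_c^\infty$ with $\|\mathsf m-\mathsf m_1\|_{p,k+100}\le\eta$. Under the bound $\|f^n\|_{p,k}\le K$, the function
\[
\bar f=\exp(C_{K,\eta}\,t^{\nu/2})\,(\mathsf m_1+\jv^{-k-4})
\]
is a supersolution. Proposition~\ref{prop:local}(a) with $j=k+100$ gives $\|(f^n-\bar f)_+\|_{p,k}\le C_K\eta$ for large $n$. Choosing first $\eta$ and then $T_0$ small, we can apply Lemma~\ref{lem:approx}.

Finally, Proposition~\ref{prop:local}(a) with $j=100$ gives $f^n\le CG_t*(\jv^{100}\mathsf m^n)$. Jensen's inequality then gives (A2).
\end{proof}

\section{A chain of beams}\label{sec:beams}
From now on $-2<\gamma<0$ and $p=1$. We write $x=(y,x_2,z)$ and $v=(u,\zeta)$ with $u\in\R^2$. All functions are independent of $x_2$.

\subsection{The data}
There are two parameters: a large number $d$, and a small number $\epsilon$ to be chosen after $d$. Put
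\[
L=d^3,\quad \kappa=d^5L,\quad \mathfrak m=2^{-\gamma-1}L^{5/2}\kappa,\quad \tau=\tfrac12(1+L^{-1}),\quad r=\epsilon^{2+2/(\gamma+2)},\quad l_n=L^{-n}.
\]
Thus $r\le\epsilon^2$ and $r^{\gamma+2}\le\epsilon^2$. Let $\psi_1$ and $\psi_2$ be smooth radial probability densities, supported in the unit balls of $\R$ and $\R^2$. Define the \emph{profiles}
\[
P^\off(z,\zeta)=\psi_2(z-d,\zeta),\qquad P^\on(z,\zeta)=\psi_2(z,\zeta-dL^{1/2}/\tau).
\]
Given $P_n\in\{0,P^\off,P^\on\}$, \emph{beam $n$} is the function $\mu_n(y,u)H_n^{\rm in}(z,\zeta)$, where
\[
\mu_n=\frac{\mathfrak m\,l_n^{3/2}}{\epsilon r^2}\,\psi_1\Big(\frac{y+(-1)^nl_n}{\epsilon l_n}\Big)\psi_2\Big(\frac{u-(-1)^ne_1}r\Big),\qquad
H_n^{\rm in}=l_n^{-2}P_n\Big(\frac z{l_n^{3/2}},\frac\zeta{l_n^{1/2}}\Big).
\]
The integral of $\mu_n$ is $\mathfrak m\,l_n^{5/2}$. Under free transport, beams $m$ and $n$ of opposite parity pass each other in the variable $y$ near the time $(l_m+l_n)/2$.

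Let $M=c_0\jv^{-k-200}$, with $c_0$ chosen so that $\ba^M_{33}(\pm e_1)=1$. We consider the regular data
\begin{equation}\label{data}
\fin=M+\sum_{n\ge1}\mu_nH_n^{\rm in},\qquad\text{with finitely many }P_n\ne0 .
\end{equation}
Their solutions are independent of $x_2$, by Theorem~\ref{thm:uniq}.

\subsection{Uniform bounds}
\begin{proposition}\label{prop:unif}
For fixed $d$ and $\epsilon$ there are $K,T_0,C$ such that the hypotheses of Lemma~\ref{lem:approx} hold for all the data \eqref{data}. Their solutions satisfy $f\ge e^{-Ct}M$ and
\begin{equation}\label{bar}
f\le(1+Ct^{\nu/2})M+\frac{C\jv^{-k-100}}{\mathsf y_0^{1/2}}\Big(1+\frac{\zeta^2}{\mathsf y_0+Kt}\Big)^{-1}+h,\qquad \mathsf y_0=|y-tu_1|+t^{5/4}.
\end{equation}
Here $\|h\|_{1,k}\le Ct^{1/8}$, and $h\le Ct^9|y-tu_1|^{-7}$ wherever $|y-tu_1|\ge4t^{5/4}$.
\end{proposition}
\begin{proof}
Assume that $\|f\|_{1,k}\le K$ on $[0,T]$, where $K\ge1$ and $T\le\min\{K^{-2},T(K,\delta)\}$. Then $|\ba^f|\le C_*K\jv^2$ with $C_*$ independent of $K$. The function $e^{-Ct}M$ is a subsolution, which gives the lower bound.

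\step{Step 1: a barrier.}
For $0\le t\le T$ put
\[
\mathsf y=\Big(T^{5/2}+\frac{(y-tu_1)^2}{\jv^2}\Big)^{1/2},\qquad
\phi=\frac{\jv^{-k-200}}{\mathsf y^{1/2}}\Big(1+\frac{\zeta^2}{\jv^2(\mathsf y+KT)}\Big)^{-1}.
\]
Then $Y\phi=0$. For $i=1,2$ we have $|\nabla_v^i\mathsf y|\le C(T^{1/4}\jv)^{-i}\mathsf y$ and $|\nabla_v^i(\zeta/\jv)|\le C\jv^{-i}$. Hence
\[
|\ba^f:D_v^2\phi|\le CK\big(T^{-1/2}+(KT)^{-1}\big)\phi\le C_1T^{-1}\phi ,
\]
with $C_1$ independent of $K$. Therefore
\[
\bar f=\exp(C_Kt^{\nu/2})\big(M+C_0e^{C_1t/T}\phi\big)
\]
is a supersolution. The beams have disjoint supports. If $l_n\ge T^{5/4}$, then $\mathsf y$ is comparable to $l_n$ on the support of beam $n$ at $t=0$. So we can choose $C_0$, independent of $K$ and $T$, such that $C_0\phi(0)$ dominates all these beams.

\step{Step 2: the small beams.}
Let $h=(f-\bar f)_+$. Then $h(0)$ is bounded by the beams with $l_n<T^{5/4}$. It is supported in $|y|\le2T^{5/4}$, has bounded support in $v$, and its integral in $(y,z,v)$ is at most $CT^{25/8}$. We apply Proposition~\ref{prop:local}(a) with $j=k+100$, and use
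\[
\iint G_T\dd x_2\dd v\le CT^{-3},\qquad \int G_T\dd x_2\le CT^6|y|^{-7}.
\]
This gives both bounds for $h$ at time $T$.

\step{Step 3: closing the estimate.}
At $t=T$ we have $c\,\mathsf y_0/\jv\le\mathsf y\le\mathsf y_0$. This gives \eqref{bar}. Integrating first in $\zeta$, we also find
\[
\|\phi(T)\|_{1,k}\le C\int\jb u^{-6}\Big(1+\frac{K^{1/2}}{|y/T-u_1|^{1/2}}\Big)\dd u\le CK^{1/2}.
\]
Thus $\|f(T)\|_{1,k}\le C_2K^{1/2}\exp(C_KT^{\nu/2})+C_KT^{1/8}$, with $C_2$ independent of $K$. This is at most $K/2$ if we choose $K$ large and then $T_0$ small.
\end{proof}

\subsection{The state of a beam}
We observe beam $n$ at time $t_n=l_{n-1}/4$. This is after it has passed all smaller beams and before it meets beam $n-1$. The variable
\[
X_n=l_{n-1}^{-3/2}z+(\tau-\tfrac14)\,l_{n-1}^{-1/2}\zeta
\]
is the height at which a free particle would meet beam $n-1$, in the units of that beam. In these units, the profile $P^\off$ places beam $n-1$ at height $d$.

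Fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\Psi^\on(X)=\chi(X-d)$ and $\Psi^\off(X)=\chi(8X/d)$. For $\bullet\in\{\on,\off\}$ let
\[
\Theta_n^\bullet=\frac1{\mathfrak m\,l_n^{5/2}}\int f(t_n)\,\Psi^\bullet(X_n)\,\chi\Big(\frac{y-t_nu_1+(-1)^nl_n}{l_n/4}\Big)\chi\Big(\frac{|u|}2\Big)\chi\Big(\frac\zeta{d^{10}l_n^{1/2}}\Big)\dd y\dd z\dd v .
\]
We say that beam $n$ is \emph{on} if $\Theta_n^\on\ge d^{-11/4}$, and \emph{off} if $\Theta_n^\off\ge1-d^{-6}$.

\section{The limit model}\label{sec:model}
Keep $d$ and $\epsilon$ fixed. Let $f^i$ be solutions with data of the form \eqref{data}, and let $n_i\to\infty$. After a reflection in $(y,u_1)$ and passing to a subsequence, we may assume that $n_i$ is even and that, for each $m\in\mathbb Z$, the profile of beam $n_i+m$ is eventually constant. We call this profile $P_m$. With $l=l_{n_i}$, put
\[
F^i(t,y,z,u,\zeta)=l^{1/2}f^i(lt,ly,l^{3/2}z,u,l^{1/2}\zeta).
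\]
We call $\sigma=(y_0,u)=(y-tu_1,u)$ the \emph{label} of a point.

\begin{proposition}\label{prop:limit}
Along a subsequence, $F^i(t)$ converges weakly on compact subsets of $\{y_0\ne0\}$, for every $t\ge0$, to
\[
F=\sum_{m\in\mathbb Z}\mu_m(\sigma)H_m(t,\sigma,z,\zeta).
\]
For a.e.\ label $\sigma$, the function $H_m$ is the bounded weak solution of
\begin{equation}\label{model}
\partial_tH_m+\zeta\partial_zH_m=\sA\,\partial_\zeta^2H_m,\qquad H_m(0)=H_m^{\rm in}.
\end{equation}
The coefficient is bounded. With $\rho_m=\int H_m\dd\zeta$, it is
\begin{equation}\label{A}
\sA(t,\sigma,z)=\ba^M_{33}(u,0)+\sum_{m'}\int|u-u'|^{\gamma+2}\,(\mu_{m'}\rho_{m'})\big(t,(y_0+tu_1-tu_1',u'),z\big)\dd u' .
\end{equation}
\end{proposition}
\begin{proof}
\step{Step 1: weak limits.}
By \eqref{bar}, $F^i$ is bounded on compact subsets of $\{y_0\ne0\}$, up to $t=0$. We rescale the last form of \eqref{L}. Each second derivative other than $\partial_\zeta^2$ acquires a factor $l^{1/2}$ or $l$. The drift acquires a factor at most $l^{1/2}$, and $l^{1/2}|\beta^{f^i}(lt)|\le C\jv l^{\nu/2}t^{(\nu-1)/2}$ by Lemmas~\ref{lem:coef}(b) and~\ref{lem:sup}. Hence, on these sets,
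\[
(\partial_t+u_1\partial_y+\zeta\partial_z)F^i=\partial_\zeta^2(\ba^{f^i}_{33}F^i)+o(1)\quad\text{in }L^2_{t,y,z}H^{-2}_{u,\zeta}.
\]
So a subsequence converges weakly at every time. The local energy inequality bounds $\partial_\zeta F^i$ in $L^2$ on the same sets. By the averaging lemma \cite{DL}, velocity averages against test functions supported in $\{y_0\ne0\}$ converge strongly in $L^2_{\rm loc}$.

\step{Step 2: the coefficient.}
Write $\ba^{f^i}_{33}=\ba^M_{33}+\ba^{f^i-M}_{33}$, and bound $|f^i-M|$ by Proposition~\ref{prop:unif}. The multiple of $M$ and the function $h$ contribute $o(1)$. Consider the middle term of \eqref{bar} in the rescaled variables. The regions $|\zeta'|\ge R$, $|u'|\ge R$ and $|y-tu_1'|\le1/R$ contribute an amount that tends to zero in $L^1_{\rm loc}$ as $R\to\infty$, uniformly in $i$.

On the remaining region, the kernel $a_{33}$ converges uniformly to $|u-u'|^{\gamma+2}$, because $\gamma>-2$. Thus $\ba^{f^i}_{33}$ is locally bounded and converges in $L^1_{\rm loc}$ to
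\[
\ba^M_{33}(u,0)+\iint|u-u'|^{\gamma+2}F\dd u'\dd\zeta' .
\]
By \eqref{bar}, this limit is bounded for bounded $u$. We may therefore pass to the limit in the equation.

\step{Step 3: disintegration.}
Testing with products of a function of $\sigma$ and a function of $(t,z,\zeta)$ gives \eqref{model} for a.e.\ label. The coefficient is independent of $\zeta$, so this is a divergence form equation with a bounded elliptic coefficient. Its bounded weak solutions are unique, by the energy estimate. This gives the stated form of $F$.
\end{proof}

The standard linear theory for \eqref{model} shows that $0\le H_m\le\|H_m^{\rm in}\|_\infty$, and that $H_m$ is a probability density in $(z,\zeta)$ unless $P_m=0$. The numbers $\Theta^\bullet_{n_i+m}$ converge to the corresponding integrals $\Theta_m^\bullet$ of $F$.

\section{Crossing of two beams}\label{sec:cross}
We now study \eqref{model}--\eqref{A} for fixed $d$ as $\epsilon\to0$. The symbol $o(1)$ refers to this limit and is uniform over all solutions of the model. Except in \eqref{transfer}, constants may depend on $d$ but not on $\epsilon$. Norms $\|\cdot\|_1$ are taken in $(z,\zeta)$.

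Let $\cS(t)$ be the semigroup of $\partial_t+\zeta\partial_z=\partial_\zeta^2$. Its kernel is Gaussian, and $\|\cS(t)\partial_\zeta G\|_1\le Ct^{-1/2}\|G\|_1$. For $t>0$ it maps probability densities to smooth functions, and the quantities $\sup_z\int|\partial_z^i\partial_\zeta^j\cS(t)H|\dd\zeta$ are bounded in terms of $t,i,j$.

If $\bar H$ is smooth in $(z,\zeta)$ and $\partial_t\bar H+\zeta\partial_z\bar H=\bar\sA\,\partial_\zeta^2\bar H+\mathcal R$, then Kato's inequality gives
\begin{equation}\label{kato}
\frac{\dd}{\dd t}\|H_m-\bar H\|_1\le\|(\sA-\bar\sA)\partial_\zeta^2\bar H\|_1+\|\mathcal R\|_1 .
\end{equation}

\subsection{Free flight}
We follow beam $1$ for $t\le1$ and beam $0$ for $t\le L/4$. For small $\epsilon$, they meet no other beam of their own parity in these intervals. Beam $1$ passes the beams $2,4,\dots$ before time $1/4$, and then beam $0$ during $[\tau-\epsilon,\tau+\epsilon]$. Beam $0$ passes the beams $3,5,\dots$ before time $t_*=\frac12+\frac1{4L}<\tau$, and then beam $1$. They meet nothing else.

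The first term of \eqref{A} is $1+O(r)$. Call $e$ the term with $m'=m$, which is the action of a beam on itself. Since $\int\mu_m(y-tu_1',u')\dd u'\le C/\epsilon$, we have
\begin{equation}\label{self}
\|e\|_{L^s_z}\le C\frac{r^{\gamma+2}}\epsilon\sup_\sigma\|\rho_m\|_{L^s_z}\le C\epsilon\sup_\sigma\|\rho_m\|_{L^s_z}\qquad(s=1,2).
\end{equation}
For $m'$ of the opposite parity, the change of variable $t\mapsto y_0'=y_0+tu_1-tu_1'$ gives, for any $\varphi\ge0$,
\begin{equation}\label{cross}
\iint|u-u'|^{\gamma+2}(\mu_{m'}\varphi)(y_0',u')\dd u'\dd t=2^{\gamma+1}(1+O(r))\int\mu_{m'}\varphi\dd\sigma' .
\end{equation}
Taking $\varphi=1$, we see that $\int\|\sA-\ba^M_{33}\|_{L^1_z}\dd t\le C$ along both beams.

We test \eqref{model} with $\jb\zeta$, whose second derivative is integrable. Since $H_m$ is bounded, the first moments of $H_m$ in $\zeta$, and hence in $z$, are bounded. It follows that $\|\rho_m\|_{L^2_z}\le C$. By the entropy inequality,
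\begin{equation}\label{fish}
\iiint\sA\,\frac{|\partial_\zeta H_m|^2}{H_m}\dd z\dd\zeta\dd t\le C .
\end{equation}

\begin{lemma}\label{lem:flight}
Suppose that beam $m\in\{0,1\}$ meets no other beam during $[s_0,s_1]$, where $s_1-s_0$ is bounded below independently of $\epsilon$. Then $\|H_m(s_1)-\cS(s_1-s_0)H_m(s_0)\|_1=o(1)$, uniformly in the label.
\end{lemma}
\begin{proof}
Here $\sA-1=O(r)+e$ and $|\sA-1|\le\sA$. By \eqref{self}, $\iint|\sA-1|\rho_m\dd z\dd t=o(1)$. By \eqref{fish} and the Cauchy--Schwarz inequality, $(\sA-1)\partial_\zeta H_m$ is $o(1)$ in $L^1_{t,z,\zeta}$.

Duhamel's formula then shows that $H_m(t)-\cS(t-s_0)H_m(s_0)$ is $o(1)$ in $L^1_{t,z,\zeta}$. So it is $o(1)$ at some time in the second half of the interval. From that time on, the second function is uniformly smooth, and \eqref{kato} and \eqref{self} finish the proof.
\end{proof}

\subsection{The transfer formula}
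Let $\jb{H_m}$ be the average of $H_m$ over the labels with respect to $\mu_m$. Let $\pi$ be the law of $X_1=z+(\tau-\frac14)\zeta$ under $\jb{H_1}(\frac14)$, with $\pi=0$ if $P_1=0$. Let $\Gamma$ be the centered Gaussian density of variance $\frac23(\tau-\frac14)^3$, and put $q=\kappa\,\pi*\Gamma$.

\begin{proposition}\label{prop:transfer}
If $P_0\ne0$, then, with $C$ independent of $d$,
\begin{equation}\label{transfer}
\Big\|\jb{H_0}(\tfrac L4)-\cS(\tfrac L4-\tau)\,e^{q(z)\partial_\zeta^2}\,\cS(\tau)P_0\Big\|_1\le Cd^{-7}+o(1).
\end{equation}
\end{proposition}
\begin{proof}
\step{Step 1: before the crossing.}
Apply \eqref{kato} on $[0,t_*]$ with $\bar H=\cS(t)P_0$. The quantity $\sup_z\int|\partial_\zeta^2\bar H|\dd\zeta$ is bounded independently of $d$. By \eqref{cross}, the beams $3,5,\dots$ contribute at most $C\kappa L^{-5}=Cd^{-7}$. Hence
\[
\|H_0(t_*)-\cS(t_*)P_0\|_1\le Cd^{-7}+o(1).
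\]
Let $t_\pm=\tau\pm\epsilon$. By Lemma~\ref{lem:flight}, $H_0(t_-)$ and $H_1(t_-)$ are within $o(1)$ of
\[
\hat H_0=\cS(t_--t_*)H_0(t_*),\qquad \hat H_1=\cS(t_--\tfrac14)H_1(\tfrac14).
\]
These functions are uniformly smooth in $(z,\zeta)$. They and their derivatives have bounded first moments in $\zeta$.

\step{Step 2: an approximate solution during the crossing.}
For $m=0,1$, let $\bar\sA_m$ be the term $m'=1-m$ of \eqref{A}, with $\rho_{m'}$ replaced by $\int\hat H_{m'}\dd\zeta$. On $[t_-,t_+]$ define
\[
q_m(t,\sigma,z)=\int_{t_-}^t\bar\sA_m\dd s,\qquad \bar H_m=e^{q_m\partial_\zeta^2}\hat H_m .
\]
Then $\int\bar H_m\dd\zeta=\int\hat H_m\dd\zeta$. Since $|\bar\sA_m|+|\partial_z\bar\sA_m|\le C/\epsilon$, both $q_m$ and $\partial_zq_m$ are bounded. So the residual $\mathcal R=\zeta\partial_z\bar H_m$ is bounded in $L^1$. Also $\sup_z\int|\partial_\zeta^2\bar H_m|\dd\zeta$ and $\|\partial_\zeta^2\bar H_m\|_1$ are bounded.

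Let $\Delta(t)=\sum_{m=0,1}\int\mu_m\|H_m-\bar H_m\|_1\dd\sigma$. The difference $\sA-\bar\sA_m$ consists of the bounded background term, the term $e$, and the coefficient generated by $H_{1-m}-\bar H_{1-m}$. We integrate \eqref{kato} against $\mu_m$ and use $\int\mu_m(y-tu_1,u)\dd u\le C/\epsilon$. This gives
\[
\Delta'\le\frac C\epsilon\Delta+C .
\]
The interval has length $2\epsilon$ and $\Delta(t_-)=o(1)$. Hence $\Delta(t_+)=o(1)$.

\step{Step 3: conclusion.}
By \eqref{cross} and the choice of $\mathfrak m$, for every label,
\[
q_0(t_+,\sigma,z)=\kappa(1+O(r))\int\jb{\hat H_1}\dd\zeta=q(z)+o(1),
\]
uniformly in $z$. Thus $\jb{H_0}(t_+)$ is within $Cd^{-7}+o(1)$ of $e^{q\partial_\zeta^2}\cS(\tau)P_0$, because $e^{q\partial_\zeta^2}$ and $\cS$ are contractions in $L^1$. Lemma~\ref{lem:flight} on $[t_+,L/4]$ gives \eqref{transfer}.
\end{proof}

\section{Proof of Theorem~\ref{thm:non}}\label{sec:non}

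\begin{lemma}\label{lem:logic}
If $d$ is large and then $\epsilon$ is small, every solution of the model has the following properties.
\begin{itemize}
\item[\rm(i)] If $P_0=P^\off$ and $\Theta_1^\on\ge d^{-11/4}$, then $\Theta_0^\on\ge2d^{-11/4}$.
\item[\rm(ii)] If $P_0=P^\off$, and either $P_1=0$ or $\Theta_1^\off\ge1-d^{-6}$, then $\Theta_0^\off\ge1-\frac12d^{-6}$.
\item[\rm(iii)] If $P_0=P^\on$ and $P_1=0$, then $\Theta_0^\on\ge2d^{-11/4}$.
\item[\rm(iv)] $\Theta_0^\on+\Theta_0^\off\le1$.
\end{itemize}
\end{lemma}
\begin{proof}
Constants in this proof are independent of $d$. Part (iv) holds because $\Psi^\on$ and $\Psi^\off$ have disjoint supports. For the other parts, choose $\epsilon$ so that the error in \eqref{transfer} is at most $Cd^{-7}$.

The second term in \eqref{transfer} is the law at time $L/4$ of the following process. Start with law $P_0$ and solve $\dd z=\zeta\dd t$, $\dd\zeta=\sqrt2\dd B$. At time $\tau$, add to $\zeta$ a centered Gaussian of variance $2q(z_\tau)$. Let $(z_\tau,\zeta_\tau)$ be the state just before this jump. Given this state, $X_0$ is Gaussian, with
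\[
\text{mean}=L^{-3/2}\big(z_\tau+(L-1)\tau\zeta_\tau\big),\qquad c\big(1+q(z_\tau)/L\big)\le\text{variance}\le C\big(1+q(z_\tau)/L\big).
\]
We always have $q\le C\kappa=Cd^5L$. So $\zeta_{L/4}$ has second moment at most $Cd^8$, and the cutoff in $\zeta$ removes probability at most $Cd^{-12}$.

(i) With probability at least $\frac12$ we have $|z_\tau-d|+|\zeta_\tau|\le C$. Since $\pi([d-2,d+2])\ge d^{-11/4}$, on this event $q(z_\tau)\ge cd^{9/4}L$. The mean of $X_0$ is then at most $1$ in absolute value, and its variance lies between $cd^{9/4}$ and $Cd^5$. Hence $|X_0-d|\le1$ with probability at least $cd^{-5/2}$. Thus $\Theta_0^\on\ge cd^{-5/2}-Cd^{-7}$.

(ii) Here $\pi$ has mass at most $d^{-6}$ outside $[-d/4,d/4]$. So for $z\ge d/2$ we have $q(z)\le C\kappa(d^{-6}+e^{-cd^2})\le L$. Outside an event of probability $Ce^{-cd^2}$, we have $d/2\le z_\tau\le2d$ and $|\zeta_\tau|\le d$. Then $X_0$ has bounded mean and variance. Hence $\Theta_0^\off\ge1-Ce^{-cd^2}-Cd^{-7}$.

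(iii) Here $q=0$. Given the initial point, $X_0$ is Gaussian with mean $d+O(L^{-1/2})$ and variance comparable to $1$. Hence $\Theta_0^\on\ge c-Cd^{-7}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:non}]
Fix $d$ and $\epsilon$ as in Lemma~\ref{lem:logic}, and then $K$ and $T_0$ as in Proposition~\ref{prop:unif}.

\step{Step 1: the states propagate in the Landau equation.}
There is $n_0$ with $t_{n_0}\le T_0$ such that, for all $n\ge n_0$ and all data \eqref{data}:
\begin{itemize}
\item if $P_n=P^\off$ and beam $n+1$ is on, then beam $n$ is on;
\item if $P_n=P^\off$, and beam $n+1$ is off or $P_{n+1}=0$, then beam $n$ is off;
\item if $P_n=P^\on$ and $P_{n+1}=0$, then beam $n$ is on;
\item $\Theta_n^\on+\Theta_n^\off\le1+d^{-6}$.
\end{itemize}
Otherwise one of these statements fails along a sequence $n_i\to\infty$. Proposition~\ref{prop:limit} then gives a solution of the model that contradicts Lemma~\ref{lem:logic}.

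\step{Step 2: two sequences with the same limiting datum.}
Let $f^N$ be the solution with $P_n=P^\off$ for $n\le N$ and $P_n=0$ for $n>N$. Let $g^N$ have the same profiles, except that $P_{N+1}=P^\on$. By Step 1 and downward induction, for $n_0\le n\le N$, beam $n$ is off in $f^N$ and on in $g^N$.

Both sequences of data converge in $L^1_{\rm loc}$ to the datum in which every profile is $P^\off$. By Lemma~\ref{lem:approx}, subsequences converge to solutions $f$ and $g$ with this datum. They satisfy (A1). The lower bound comes from Proposition~\ref{prop:unif}, and the logarithmic entropy bound from Lemma~\ref{lem:sup}.

\step{Step 3: conclusion.}
For each $n\ge n_0$, the numbers $\Theta_n^\bullet$ pass to the limit. So $\Theta_n^\off\ge1-d^{-6}$ for $f$, and hence $\Theta_n^\on\le2d^{-6}$ for $f$. On the other hand, $\Theta_n^\on\ge d^{-11/4}$ for $g$. Therefore $f(t_n)\ne g(t_n)$ for every $n\ge n_0$.
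\end{proof}

\begin{thebibliography}{99}
\bibitem{AGS} R.~Alonso, M.~P.~Gualdani and W.~Sun, \emph{The $\mathcal M$-operator and uniqueness of nonlinear kinetic equations}, arXiv:2506.20775.
\bibitem{CSS} S.~Cameron, L.~Silvestre and S.~Snelson, \emph{Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials}, Ann. Inst. H. Poincar\'e C 35 (2018).
\bibitem{CP} M.~P.~Coiculescu and S.~Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, preprint, 2025.
\bibitem{DS} D.~Deng and S.~Sakamoto, \emph{Uniqueness and zeroth-order analysis of weak solutions to the non-cutoff Boltzmann equation}, arXiv:2602.15601.
\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions, \emph{Global weak solutions of Vlasov--Maxwell systems}, Comm. Pure Appl. Math. 42 (1989).
\bibitem{DY} H.~Dong and T.~Yastrzhembskiy, \emph{Global Schauder estimates for kinetic Kolmogorov--Fokker--Planck equations}, preprint, 2022.
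\bibitem{FRW} X.~Fern\'andez-Real, X.~Ros-Oton and M.~Weidner, \emph{Regularity for the Boltzmann equation conditional to pressure and moment bounds}, Comm. Math. Phys. (2025).
\bibitem{FG} N.~Fournier and H.~Gu\'erin, \emph{Well-posedness of the spatially homogeneous Landau equation for soft potentials}, J. Funct. Anal. 256 (2009).
\bibitem{GGL} W.~Golding, M.~Gualdani and A.~Loher, \emph{Global smooth solutions to the Landau--Coulomb equation in $L^{3/2}$}, arXiv:2401.06939.
\bibitem{GHS} W.~Golding, C.~Henderson and L.~Silvestre, \emph{Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations}, arXiv:2605.20426.
\bibitem{GIMV} F.~Golse, C.~Imbert, C.~Mouhot and A.~F.~Vasseur, \emph{Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 19 (2019).
\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988).
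\bibitem{GM} J.~Guerand and C.~Mouhot, \emph{Quantitative De Giorgi methods in kinetic theory}, J. \'Ec. polytech. Math. 9 (2022).
\bibitem{HJL} L.-B.~He, J.~Ji and Y.~Luo, \emph{Existence, uniqueness and smoothing estimates for spatially homogeneous Landau--Coulomb equation in $H^{-1/2}$ space with polynomial tail}, arXiv:2412.07287.
\bibitem{HS} C.~Henderson and S.~Snelson, \emph{$C^\infty$ smoothing for weak solutions of the inhomogeneous Landau equation}, Arch. Ration. Mech. Anal. 236 (2020).
\bibitem{HSTmass} C.~Henderson, S.~Snelson and A.~Tarfulea, \emph{Local existence, lower mass bounds, and a new continuation criterion for the Landau equation}, J. Differential Equations 266 (2019).
\bibitem{HST} C.~Henderson, S.~Snelson and A.~Tarfulea, \emph{Local solutions of the Landau equation with rough, slowly decaying initial data}, Ann. Inst. H. Poincar\'e C 37 (2020).
\bibitem{HW} C.~Henderson and W.~Wang, \emph{Kinetic Schauder estimates with time-irregular coefficients and uniqueness for the Landau equation}, arXiv:2205.12930.
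\bibitem{IS} C.~Imbert and L.~Silvestre, \emph{Global regularity estimates for the Boltzmann equation without cut-off}, J. Amer. Math. Soc. 35 (2022).
\bibitem{OA} OpenAI, \emph{Nonuniqueness for the periodic hard-sphere Boltzmann equation}, preprint, 2026, github.com/openai/math.
\bibitem{Si} L.~Silvestre, \emph{Upper bounds for parabolic equations and the Landau equation}, J. Differential Equations 262 (2017).
\bibitem{Tabary} C.~Tabary, \emph{Weak-strong uniqueness for the Landau equation by a relative entropy method}, arXiv:2505.21120.
\bibitem{W} W.~Wang, \emph{Weak--strong uniqueness for the Landau equation}, arXiv:2611.27178.
\end{thebibliography}

\end{document}
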